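\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Sn{\mathbb{S}^n}
\def\cR{\mathcal{R}}
\def\cK{\mathcal{K}}
\def\Rm{\mathrm{Rm}}
\def\so{\mathfrak{so}}
\def\s{\mathfrak{s}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[Rigidity of maps to pinched spheres]{Rigidity of area non-increasing maps to pinched spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that Llarull's scalar curvature rigidity theorem remains true when the round sphere is replaced by any sphere whose sectional curvature is $0.99$-pinched, in every dimension $n\ge3$. In even dimensions, pointwise $\frac{11}{12}$-pinching is enough. The constants do not depend on $n$, so the curvature operator of the target may be indefinite, in contrast with the theorem of Goette-Semmelmann \cite{GS}. The domain is a closed spin manifold whose metric need only be continuous, and the map need only be Lipschitz and area non-increasing. The proof combines dimension-free estimates for twisted Dirac operators with a deformation of the Levi-Civita connection to flat connections.
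\end{abstract}

\maketitle

\section{Introduction}

A basic problem in scalar curvature geometry is to decide which metrics cannot be enlarged without lowering their scalar curvature somewhere. Gromov \cite[Problem C]{GromovDozen} asked for verifiable criteria for this property, see also \cite{GromovLecture}. The model result is the following.

\begin{thm}[Llarull \cite{Llarull}]
Let $(M^n,g)$, $n\ge3$, be a closed connected spin manifold with scalar curvature $\cR(g)\ge n(n-1)$. Then every smooth area non-increasing map of non-zero degree from $M$ to the unit sphere is an isometry.
\end{thm}

Here $f$ is area non-increasing if $|df(X)\wedge df(Y)|\le|X\wedge Y|$ for all $X,Y$. This holds in particular for $1$-Lipschitz maps, for which the spin assumption was recently removed by Wang-Wang-Xie-Zhu \cite{WWXZ}.

One line of work lowers the regularity. Cecchini-Hanke-Schick \cite{CHS} treated $W^{1,p}$ metrics, $p>n$, and Lipschitz maps in even dimensions; see \cite{Baer,CHSS} for odd dimensions. Lee-Tam \cite{LeeTam} used the Ricci flow and the harmonic map heat flow to treat continuous metrics and $1$-Lipschitz maps in all dimensions. They left open the case of area non-increasing maps.

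Another line of work changes the target $(N,h)$, the hypothesis becoming $\cR(g)\ge\cR(h)\circ f$. Goette-Semmelmann \cite{GS} treated targets with non-negative curvature operator and non-zero Euler characteristic. The condition on the Euler characteristic, which excludes odd dimensions, has been removed for strictly convex hypersurfaces and their products \cite{LSW,LZ,FSS} and for symmetric spaces \cite{CLTZ}. All these targets still have non-negative curvature operator. It is natural to ask for a criterion in terms of the {\sl sectional} curvature. In dimension four, Bettiol-Goodman \cite{BG} found one by means of the Finsler-Thorpe trick. In higher dimensions, the pinching needed to force a non-negative curvature operator tends to $1$ as $n\to\infty$, see \cite{BK}.

In this work we show that a fixed pinching constant suffices in all dimensions, even or odd, and at the regularity considered by Lee-Tam. We use the following notion.

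\begin{defn}\label{d-weak}
Let $g$ be a $C^0$ metric and $\varphi$ a continuous function on a closed manifold $M^n$. We write $\cR(g)\ge\varphi$ if there are smooth metrics $g_j\to g$ in $C^0$ such that the negative part of $\cR(g_j)-\varphi$ tends to zero in $L^{n/2}(M)$.
\end{defn}

This holds if $g$ is smooth and satisfies the inequality pointwise. For constant $\varphi$, it also holds under the definition used in \cite{LeeTam}.

\begin{thm}\label{t-main}
Let $n\ge3$ and let $h$ be a smooth metric on $\Sn$ whose sectional curvature satisfies one of the following:
\begin{enumerate}
\item[(i)] $\frac{99}{100}\le\sec(h)\le1$;
\item[(ii)] $n$ is even and $\frac{11}{12}k\le\sec(h)\le k$ for a positive continuous function $k$ on $\Sn$.
\end{enumerate}
Let $M^n$ be a closed connected spin manifold with a $C^0$ metric $g$. Let $f:(M,g)\to(\Sn,h)$ be a Lipschitz map of non-zero degree which is area non-increasing almost everywhere. If $\cR(g)\ge\cR(h)\circ f$ in the sense of Definition~\ref{d-weak}, then $f$ is a distance isometry.
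\end{thm}

In particular, a smooth metric $g$ on $\Sn$ with $g\ge h$ on $2$-vectors and $\cR(g)\ge\cR(h)$ must equal $h$. For round $h$, the theorem contains the main theorem of \cite{LeeTam} and the case left open there.

\begin{rem}
Multiply the round metric of an odd-dimensional $\Sn$ by $1+\varepsilon$ along the Hopf fibres. The sectional curvatures then lie in $[1-3\varepsilon,1+\varepsilon]$, while the curvature operator has the eigenvalue $1-n\varepsilon$ on the horizontal K\"ahler form. Taking $\varepsilon=\frac1{500}$ and $n>500$, rescaling and perturbing, we get an open set of metrics which satisfy (i) and have indefinite curvature operator at every point.
\end{rem}

As in \cite{CHS,LeeTam}, the low regularity gives a statement for domains by gluing. No convexity of the boundary is needed.

\begin{cor}\label{c-domain}
Let $h$ be as in Theorem~\ref{t-main} and let $\Omega\subset\Sn$ be a domain with smooth boundary. Let $g$ be a smooth metric on $\overline\Omega$ such that
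\begin{enumerate}
\item[(i)] $g\ge h$ on $2$-vectors and $\cR(g)\ge\cR(h)$;
\item[(ii)] $g$ and $h$ induce the same metric on $\partial\Omega$;
\item[(iii)] the mean curvatures $H=\operatorname{div}_{\partial\Omega}\nu$, $\nu$ the outward unit normal, satisfy $H(g)\ge H(h)$.
\end{enumerate}
Then $g=h$.
\end{cor}

We have not optimized the constants. Our argument does not reach $\frac14$-pinching, or pointwise pinching in odd dimensions, and it needs the spin assumption.

Let us describe the proof. The curvature term of the twisted Dirac operator has degree four in Clifford variables, and estimating it term by term loses a factor which grows with $n$. We instead bound its square by a term of the same kind, which gives a quadratic inequality for the best constant. The cancellation behind this step, that of the top order part in an anticommutator of cubic expressions, is familiar in the theory of fermionic systems, see \cite{Christiansen,HO}. In odd dimensions we obtain a harmonic spinor from spectral flow, following \cite{LSW,Baer}. Since $h$ need not embed as a hypersurface, we construct the required flat connections by the method of Ruh \cite{Ruh} and Grove-Karcher-Ruh \cite{GKR}. The last step uses quasiregular maps, as in \cite{CHS}.

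Section~\ref{s-alg} contains the pointwise estimates and Section~\ref{s-path} the path of connections. Theorem~\ref{t-main} and Corollary~\ref{c-domain} are proved in Section~\ref{s-proof}.

\section{Dimension-free estimates of curvature terms}\label{s-alg}

Let $e_1,\dots,e_n$ be an orthonormal basis of $\R^n$, $n\ge3$. We identify $\Lambda^2\R^n$ with $\so(n)$ by $(X\wedge Y)Z=\la Y,Z\ra X-\la X,Z\ra Y$. The elements $e_i\wedge e_j$, $i<j$, are orthonormal. For a real $4$-tensor $A$, put
$$
\|A\|=\max\{|A(X,Y,Z,U)|:\ |X|=|Y|=|Z|=|U|=1\}.
$$
If $A$ is skew in $X,Y$ and in $Z,U$, we view it as an $\so(n)$-valued $2$-form through $\la A(X,Y),Z\wedge U\ra=A(X,Y,Z,U)$, and write $A_{ij}=A(e_i,e_j)$. Then $\|A\|$ is the least constant such that the operator norm of $A(X,Y)$ is at most $\|A\|\,|X\wedge Y|$. We use the same notation for $\so(m)$-valued $2$-forms.

The curvature tensor of the unit sphere is $I(X,Y)=X\wedge Y$. Every algebraic curvature tensor $T$ satisfies Berger's inequality
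\begin{equation}\label{e-berger}
\|T\|\le\tfrac43\max|\sec(T)|.
\end{equation}
Indeed, let $B(X,Z;Y,U)$ be the polarization of $T(X,Y,X,Y)$ in $X$ and in $Y$. It is symmetric in each pair, so $|B|\le\max|\sec(T)|$ on unit vectors. The Bianchi identity gives $\frac32T(X,Y,Z,U)=B(X,Z;Y,U)-B(Y,Z;X,U)$.

On $\Lambda^*\R^n$, let $a_i$ be the contraction with $e_i$ and let $a_i^*=e_i\wedge\cdot$. The natural representation $\rho$ of $\so(n)$ is given by $L_{ij}:=\rho(e_i\wedge e_j)=a_i^*a_j-a_j^*a_i$. For any $4$-tensor $A$, set
$$
w_A(\phi)=\frac14\sum_{i,j,k,l}A(e_i,e_j,e_k,e_l)\la L_{ij}\phi,L_{kl}\phi\ra .
$$
For a curvature tensor $T$, this is the quadratic form of the Weitzenb\"ock operator $W(T)$ in the Bochner formula for the Hodge Laplacian. On $p$-forms, $W(I)=p(n-p)$.

\begin{lma}\label{l-forms}
For every $4$-tensor $A$ and every $\phi\in\Lambda^p\R^n$,
$$
|w_A(\phi)|\le7p(n-p)\|A\|\,|\phi|^2 .
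$$
\end{lma}

\begin{proof}
We may assume $0<p<n$. Let $K$ be the best constant in place of $7$ for this $n$ and $p$. Skew-symmetrizing $A$ in each pair of arguments preserves $w_A$ and does not increase $\|A\|$. So there are an $\so(n)$-valued $2$-form $A$ with $\|A\|\le1$ and a unit $\phi$ with $|w_A(\phi)|=Kp(n-p)$. Write $\rho_{ij}=\rho(A_{ij})$ and
$$
u_i=\sum_ja_j\rho_{ij}\phi,\qquad v_i=\sum_ja_j^*\rho_{ij}\phi .
$$
Since $\rho_{ij}=-\rho_{ji}$,
$$
w_A(\phi)=\sum_{i,j}\la\rho_{ij}\phi,a_i^*a_j\phi\ra=-\sum_i\la u_i,a_i\phi\ra=-\sum_i\la v_i,a_i^*\phi\ra .
$$
We have $\sum|a_i\phi|^2=p$ and $\sum|a_i^*\phi|^2=n-p$. Applying the Cauchy-Schwarz inequality to the last two expressions and adding, we get
\begin{equation}\label{e-cs}
nK^2p(n-p)=\Big(\frac1p+\frac1{n-p}\Big)w_A(\phi)^2\le\sum_i\big(|u_i|^2+|v_i|^2\big).
\end{equation}
Because $a_k^*a_j+a_ka_j^*=\delta_{jk}+L_{kj}$, the right hand side equals
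$$
\sum_{i,j}|\rho_{ij}\phi|^2-\la G\phi,\phi\ra,\qquad G=\sum_{i,j,k}\rho_{ik}L_{kj}\rho_{ij}.
$$
Interchanging $j$ and $k$ shows that $2G=\sum(\rho_{ik}L_{kj}\rho_{ij}-\rho_{ij}L_{kj}\rho_{ik})$. The identity $xLy-yLx=[x,L]y+L[x,y]+[L,y]x$ then gives
$$
G=\sum_{i,j}\rho(B_{ij})\rho_{ij}+\frac12\sum_{k,j}L_{kj}\rho(C_{kj}),
$$
where
\begin{equation}\label{e-C}
B_{ij}=\sum_k[A_{ik},e_k\wedge e_j],\qquad C_{kj}=\sum_i[A_{ik},A_{ij}].
\end{equation}
Hence the right hand side of \eqref{e-cs} is $w_{A'}(\phi)+w_{A''}(\phi)+w_C(\phi)$, with
\begin{align*}
A'(X,Y,Z,U)&=\sum_{i,j}\la A_{ij},X\wedge Y\ra\la A_{ij},Z\wedge U\ra,\\
A''(X,Y,Z,U)&=\sum_{i,j}\la A_{ij},X\wedge Y\ra\la B_{ij},Z\wedge U\ra .
\end{align*}

Let $X,Y,Z,U$ be unit vectors. The matrix $\mu_{ij}=\la A_{ij},X\wedge Y\ra$ has operator norm at most $1$, and so has Hilbert-Schmidt norm at most $\sqrt n$. Thus $\|A'\|\le n$. Next, the linear map $r(V)=\sum_kA(V,e_k)e_k$ has norm at most $n$, and $B_{ij}=r(e_i)\wedge e_j+\sum_ke_k\wedge A_{ik}e_j$. Therefore
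\begin{align*}
\la B_{ij},Z\wedge U\ra={}&\la r(e_i),Z\ra\la e_j,U\ra-\la r(e_i),U\ra\la e_j,Z\ra\\
&+\la A(e_i,Z)e_j,U\ra-\la A(e_i,U)e_j,Z\ra .
\end{align*}
As matrices in $i,j$, the first two terms have rank at most one and norm at most $n$, and the last two have operator norm at most $1$. The pairing of each with $\mu$ is at most $n$ in absolute value, so $\|A''\|\le4n$. Finally, $C(X,Y)=\sum_i[A(e_i,X),A(e_i,Y)]$ gives $\|C\|\le2n$.

By \eqref{e-cs} and the definition of $K$, we conclude that $nK^2\le7nK$.
\end{proof}

Let $c_1,\dots,c_n$ denote Clifford multiplication by $e_1,\dots,e_n$ on the complex spinor module $S_n$. These operators are skew-adjoint and $c_i^2=-1$. For $m\ge n$, let $\bar c$ be Clifford multiplication on $S_m$ and let $\s$ be the spin representation of $\so(m)$. Thus $\s(X\wedge Y)=-\frac12\bar c(X)\bar c(Y)$ for $X\perp Y$. For an $\so(m)$-valued $2$-form $A$ on $\R^n$, consider the self-adjoint operator
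$$
\cK(A)=\sum_{i<j}c_ic_j\otimes\s(A_{ij})\quad\text{on }S_n\otimes S_m .
$$
It is the twisting term in the Lichnerowicz formula.

\begin{lma}\label{l-spin}
The operator norm of $\cK(A)$ is at most $m^2\|A\|$.
\end{lma}

\begin{proof}
Let $K$ be the best constant in $|\cK(A)|\le Km^2\|A\|$. Choose $A$ with $\|A\|=1$ and a unit $\psi$ with $|\la\cK(A)\psi,\psi\ra|=Km^2$. Put $u_i=\sum_j(c_j\otimes\s(A_{ij}))\psi$. Then $\la\cK(A)\psi,\psi\ra=\frac12\sum_i\la c_iu_i,\psi\ra$, so
$$
K^2m^4\le\frac m4\sum_i|u_i|^2=\frac m4\Big(\sum_{i,j}|\s(A_{ij})\psi|^2+\la\cK(C)\psi,\psi\ra\Big),
$$
with $C$ as in \eqref{e-C}. As before, $\|C\|\le2m$.

The tensor $A'$ of the previous proof is now a tensor on $\R^m$ with $\|A'\|\le m$. By Lemma~\ref{l-forms}, $-\sum\rho(A_{ij})^2\le\frac74m^3$ on $\Lambda^*\R^m$. Since $S_m\otimes S_m$ is a sum of complexified exterior powers,
$$
-\sum_{i,j}\big(\s(A_{ij})\otimes1+1\otimes\s(A_{ij})\big)^2\le\tfrac74m^3 .
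$$
Take the normalized trace over the second factor. The cross terms vanish because $\s(A_{ij})$ is trace free, and we obtain $-\sum\s(A_{ij})^2\le\frac74m^3$. Hence $K^2\le\frac7{16}+\frac K2$, which implies $K<1$.
\end{proof}

For a linear map $P:\R^n\to\R^n$, write $(P^*A)(X,Y)=A(PX,PY)$. Choose orthonormal bases with $Pe_i=\lambda_i\bar e_i$ and $\lambda_1\ge\dots\ge\lambda_n\ge0$. The operators
\begin{equation}\label{e-b}
b_i=c_i\otimes\bar c(\bar e_i)
\end{equation}
are commuting self-adjoint involutions of $S_n\otimes S_n$, and $\cK(P^*I)=-\frac12\sum_{i<j}\lambda_i\lambda_jb_ib_j$. Hence
\begin{equation}\label{e-Pi}
\begin{split}
\Pi(P):={}&\frac{n(n-1)}4+\cK(P^*I)\\
={}&\frac12\sum_{i<j}(1-\lambda_i\lambda_j)+\frac14\sum_{i<j}\lambda_i\lambda_j(b_i-b_j)^2 .
\end{split}
\end{equation}
If $P$ is area non-increasing, all these terms are non-negative. This is Llarull's estimate. We now extend it to pinched tensors.

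\begin{prop}\label{p-point}
Let $T$ be a curvature tensor with $\frac{11}{12}k\le\sec(T)\le k$, $k>0$, and let $\cR(T)$ be its scalar curvature. If $P$ is area non-increasing, then
$$
\tfrac14\cR(T)+\cK(P^*T)\ge\tfrac k{24}\Pi(P).
$$
\end{prop}

\begin{proof}
By scaling we may take $k=24$. Put $T'=T-I$. It suffices to prove
\begin{equation}\label{e-two}
-\tfrac14\cR(T')\le\cK(P^*T')\le\tfrac14\cR(T').
\end{equation}
We have $T'=22I+T''$ with $|\sec(T'')|\le1$. By \eqref{e-berger} and Lemma~\ref{l-forms}, $|W(T'')|\le\frac{28}3p(n-p)$ on $p$-forms. Since $p(n-p)\le\frac13n(n-1)$ for $n\ge3$,
$$
0\le W(T')\le\tfrac{94}9n(n-1)\le\tfrac{21}2n(n-1)\le\tfrac12\cR(T').
$$

If $P$ is an isometry, of either orientation, we use it to identify the two copies of $\R^n$. Then $S_n\otimes S_n$ becomes a sum of exterior powers, and $\frac14\cR(T')+\cK(P^*T')$ becomes $W(T')$. This is the standard comparison of the Lichnerowicz and Bochner formulas for $d+d^*$, see \cite[II.8]{LM} and \cite{BG}. So \eqref{e-two} holds for isometries.

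In general,
$$
\cK(P^*T')=\sum_{i<j}\lambda_i\lambda_j\,c_ic_j\otimes\s\big(T'(\bar e_i,\bar e_j)\big)=:\cK_\lambda
$$
is affine in each $\lambda_i$. Let $\ell=\max\{\lambda_1,1\}$. As $P$ is area non-increasing, $\lambda$ lies in the box $[-\ell,\ell]\times[-\ell^{-1},\ell^{-1}]^{n-1}$. So $\cK_\lambda$ is a convex combination of its values at the vertices. At the vertex $(\epsilon_1\ell,\epsilon_2\ell^{-1},\dots,\epsilon_n\ell^{-1})$, $\epsilon_i=\pm1$, the value is
$$
\frac{1+\ell^{-2}}2\,\cK_{(\epsilon_1,\epsilon_2,\dots,\epsilon_n)}-\frac{1-\ell^{-2}}2\,\cK_{(-\epsilon_1,\epsilon_2,\dots,\epsilon_n)} .
$$
Both operators come from isometries, so this has norm at most $\frac14\cR(T')$. This proves \eqref{e-two}.
\end{proof}

\section{A path of connections on a pinched sphere}\label{s-path}

In this section $n\ge3$ is odd and $N=(\Sn,h)$ satisfies $\frac{99}{100}\le\sec(h)\le1$. Norms of linear maps are operator norms. Let $E=TN\oplus\R e$ with $|e|=1$, and extend the Levi-Civita connection $\nabla$ by $\nabla e=0$. For $|t|\le1$, define metric connections on $E$ by
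$$
D^t_X=\nabla_X+t\,X\wedge e .
$$
Since $\nabla$ is torsion free and $[X\wedge e,Y\wedge e]=-X\wedge Y$, the curvature of $D^t$ is
\begin{equation}\label{e-Ft}
F^t=\Rm(h)-t^2I,
\end{equation}
acting trivially on $e$. By \eqref{e-berger}, $\|F^1\|\le\beta:=\frac1{75}$. The next lemma is a version of the construction in \cite{Ruh,GKR}. We include a proof since we need explicit constants.

\begin{lma}\label{l-flat}
There is a smooth isometric trivialization $U:N\times\R^{n+1}\to E$ with $|D^1_XU|\le\frac15|X|$.
\end{lma}

\begin{proof}
We use two facts from the proof of the sphere theorem \cite[Chapter 13]{doCarmo}. The injectivity radius of $N$ is at least $\pi$. If $p,q$ realize the diameter, then $N=B(p,R)\cup B(q,R)$ whenever $\pi/(2\sqrt{0.99})<R<\pi$. We take $R=1.6$.

Let $u_p$ be an orthonormal frame of $E$ over $B(p,\pi)$ which is $D^1$-parallel along the geodesics from $p$. Let $X$ be a unit vector at distance $r$ from $p$, perpendicular to the radial geodesic $\gamma$. Let $J$ be the Jacobi field with $J(0)=0$ and $J(r)=X$. Then $D^1_{\gamma'}D^1_Ju_p=F^1(\gamma',J)u_p$. By Rauch's theorem, $|J(s)|\le\sin s/\sin r$ for $s\le r$. Integrating, we get
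\begin{equation}\label{e-radial}
|D^1_Xu_p|\le\beta\tan(r/2).
\end{equation}
The radial derivative vanishes, so this holds for all unit $X$. Define $u_q$ in the same way.

Let $r=d(p,\cdot)$, so that $\{r\ge1.6\}\subset B(q,1.6)$. Changing $u_q$ by a constant orthogonal matrix, we may assume $u_q=u_p$ at one point of the sphere $\{r=1.6\}$. By Rauch's theorem, this sphere has intrinsic diameter at most $\pi/\sqrt{0.99}<3.2$. Since $\tan0.8<1.03$, the derivative of $u_q^{-1}u_p$ is at most $2.06\beta$ along the sphere. It is at most $1.03\beta$ in the radial direction on the annulus $\{1.6\le r\le2.4\}$. Hence on this annulus
$$
|u_p-u_q|\le(3.2\cdot2.06+0.8\cdot1.03)\beta<0.1 .
$$

Choose a smooth function $\chi(r)\in[0,1]$ which is $1$ for $r\le1.6$ and $0$ for $r\ge2.4$, with $|\chi'|\le1.3$. Put $u=\chi u_p+(1-\chi)u_q$. At each point $u$ is within $0.05$ of an isometry. By \eqref{e-radial} and $\tan1.2<2.6$, for unit $X$,
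$$
|D^1_Xu|\le2.6\beta+0.13<0.17 .
$$
Let $u=UH$ be the polar decomposition, so $H\ge0.95$. The skew matrix $\omega=U^{-1}D^1_XU$ satisfies $\omega H+H\omega=Q-Q^*$, where $Q=U^{-1}D^1_Xu$. Therefore
$$
\omega=\int_0^\infty e^{-sH}(Q-Q^*)e^{-sH}ds,\qquad|\omega|\le\frac{0.17}{0.95}<\frac15 .\qedhere
$$
\end{proof}

Let $a(X)=-(D^1_XU)U^{-1}$, and let $\iota$ be the reflection of $E$ with $\iota e=-e$. Note that $D^{-t}=\iota D^t\iota$ for $|t|\le1$. We extend the path to $t\in[-2,2]$ by
$$
D^t=D^1+(t-1)a,\qquad D^{-t}=\iota D^t\iota\qquad(1\le t\le2).
$$
The frame $U$ is parallel at $t=2$, so the connections at both ends are flat. For $t=1+\tau$, $0\le\tau\le1$, it follows that
$$
F^t(X,Y)=(1-\tau)F^1(X,Y)-\tau(1-\tau)[a(X),a(Y)] .
$$
Thus
\begin{equation}\label{e-small}
\|F^t\|\le\tfrac1{75}+\tfrac1{50}=\tfrac1{30}\qquad\text{for }1\le|t|\le2 .
\end{equation}

Let $S^\pm(E)$ be the half-spinor bundles of $E$. The bundle $S^+(E)$, with the connection induced by $D^0$, is the spinor bundle $S_N$ of $N$. So each $D^t$ induces a unitary connection on $S_N$. For a linear map $P:\R^n\to T_yN$, put
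$$
Z_t(P)=\tfrac14\cR(h)(y)+\cK(P^*F^t)\quad\text{on }S_n\otimes(S_N)_y .
$$

\begin{lma}\label{l-positive}
If $P$ is area non-increasing, then for $|t|\le2$,
$$
Z_t(P)\ge\tfrac1{24}\max\{1-t^2,0\}\,\Pi(P)+\tfrac12\min\{t^2,1\}.
$$
\end{lma}

\begin{proof}
Let $1\le|t|\le2$. We have $\|P^*F^t\|\le\|F^t\|$. Apply Lemma~\ref{l-spin} with $m=n+1$, and use \eqref{e-small} and $(n+1)^2\le\frac83n(n-1)$. This gives
$$
Z_t(P)\ge\Big(\frac{99}{400}-\frac4{45}\Big)n(n-1)\ge\frac12 .
$$
For $|t|\le1$, \eqref{e-Ft} gives $Z_t=(1-t^2)Z_0+t^2Z_1$. Now apply Proposition~\ref{p-point} with $k=1$ to $Z_0$.
\end{proof}

\begin{lma}\label{l-kernel}
Let $M^n$ be a closed spin manifold with a smooth metric, and let $f:M\to N$ be smooth of non-zero degree. Then for some $t\in[-2,2]$, the Dirac operator of $M$ twisted by $f^*(S_N,D^t)$ has non-zero kernel.
\end{lma}

\begin{proof}
Let $\nu=U^{-1}e$, a map from $N$ to the unit sphere of $\R^{n+1}$. We have $d\nu(X)=U^{-1}(X+a(X)e)$, so $|d\nu(X)|\ge\frac45|X|$. Thus $\nu$ is a covering map, and its degree is $\pm1$.

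We may assume that $U$ preserves orientation. Since $N$ is simply connected, $U$ trivializes $S^\pm(E)$, and the connection at $t=2$ becomes $d$. Clifford multiplication by $e$ carries $D^{-t}$ on $S^+(E)$ to $D^t$ on $S^-(E)$. Hence the connection on $S^+(E)$ at $t=-2$ is $\gamma^{-1}\circ d\circ\gamma$, where $\gamma=\bar c(\nu):S_{n+1}^+\to S_{n+1}^-$.

By the index formula for spectral flow \cite{Getzler}, the spectral flow of the twisted Dirac operators along our path is $\pm\int_M\hat A(M)\,\mathrm{ch}(\gamma\circ f)$, where $\mathrm{ch}$ is the odd Chern character. On the unit sphere, the odd Chern character of $x\mapsto\bar c(x)$ has integral $\pm1$, compare \cite{LSW,Baer}. So the spectral flow is $\pm\deg(\nu\circ f)\ne0$.
\end{proof}

\section{Proof of Theorem~\ref{t-main}}\label{s-proof}

\begin{proof}[Proof of Theorem~\ref{t-main}]
Let $N=(\Sn,h)$ and let $g_j$ be as in Definition~\ref{d-weak}. Embed $N$ in a Euclidean space, mollify $f$ and project back to $N$. This gives smooth, uniformly Lipschitz maps $f_j:M\to N$, homotopic to $f$, such that $f_j\to f$ uniformly and $df_j\to df$ almost everywhere. Using $g_j$ to measure norms, set
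$$
\theta_j=\max\{1,|\Lambda^2df_j|\},\qquad P_j=\theta_j^{-1/2}df_j .
$$
Then $P_j$ is area non-increasing for $g_j$, and $\theta_j\to1$ boundedly almost everywhere.

\medskip
{\sl Step 1. The differential $df$ is an isometry almost everywhere.}
If $n$ is odd, Lemma~\ref{l-kernel} gives $t_j\in[-2,2]$ and a harmonic spinor $\psi_j\ne0$ on $(M,g_j)$ twisted by $f_j^*(S_N,D^{t_j})$. If $n$ is even, the Dirac operators twisted by $f_j^*S_N^\pm$ have indices differing by $\pm\chi(N)\deg f\ne0$, as in \cite{Llarull,GS}. So there is a harmonic spinor $\psi_j\ne0$ twisted by $f_j^*S_N$ with its Levi-Civita connection. In this case we put $t_j=0$ and $Z_0(P)=\frac14\cR(h)+\cK(P^*\Rm(h))$.

In both cases, Lemma~\ref{l-positive} or Proposition~\ref{p-point} gives a constant $\kappa>0$ with
\begin{equation}\label{e-Z}
Z_{t_j}(P_j)\ge\kappa\max\{1-t_j^2,0\}\,\Pi(P_j)+\kappa\min\{t_j^2,1\}.
\end{equation}
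Normalize $\|\psi_j\|_{L^2}=1$ and let $\nabla^t$ denote the twisted spinor connection. Replacing $df_j$ by $P_j$ changes the twisting term by at most $C(\theta_j-1)$. Also $\cR(h)\circ f_j\to\cR(h)\circ f$ uniformly. So the Lichnerowicz formula gives
$$
\int_M|\nabla^{t_j}\psi_j|^2+\la Z_{t_j}(P_j)\psi_j,\psi_j\ra\le\int_M\eta_j|\psi_j|^2,
$$
where $\eta_j\ge0$ and $\|\eta_j\|_{L^{n/2}}\to0$. The metrics $g_j$ have uniform Sobolev and Poincar\'e constants. By Kato's inequality, the right hand side is at most $C\|\eta_j\|_{L^{n/2}}(1+\|\nabla^{t_j}\psi_j\|_{L^2}^2)$. With \eqref{e-Z}, we deduce
\begin{equation}\label{e-limit}
t_j\to0,\qquad\|\nabla^0\psi_j\|_{L^2}\to0,\qquad\int_M\la\Pi(P_j)\psi_j,\psi_j\ra\to0 .
\end{equation}
Here we used that $\nabla^{t_j}-\nabla^0=O(|t_j|)$, as the $f_j$ are uniformly Lipschitz.

By the Kato and Poincar\'e inequalities, $|\psi_j|^2\to V^{-1}$ in $L^1$, where $V$ is the volume of $(M,g)$. By \eqref{e-Pi} and \eqref{e-limit}, the singular values of $df$ therefore satisfy $\lambda_i\lambda_l=1$ for all $i\ne l$, almost everywhere. As $n\ge3$, they all equal $1$.

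The same two formulas show that the involutions \eqref{e-b} associated with $P_j$ satisfy
\begin{equation}\label{e-bb}
\sum_{i<l}\int_M|(b_i-b_l)\psi_j|^2\to0 .
\end{equation}

\medskip
{\sl Step 2. The function $\sigma=\det df\in\{\pm1\}$ is constant almost everywhere.}
Let $\Theta$ be the tensor product of the Clifford multiplications by the oriented volume elements of $M$ and $N$. It is parallel for $\nabla^0$. We have $b_1\cdots b_n=\sigma_j\Theta$, where $\sigma_j=\pm1$ is the relative orientation of the singular value frames $e_i$ and $\bar e_i$. By Step 1, $\sigma_j\to\sigma$ almost everywhere.

Suppose $n$ is even. By \eqref{e-bb}, $b_1\cdots b_n\psi_j-\psi_j\to0$ in $L^2$. So $\la\Theta\psi_j,\psi_j\ra\to\sigma V^{-1}$ in $L^1$. By \eqref{e-limit}, the differentials of these functions tend to zero in $L^1$. Hence $\sigma$ is constant.

Suppose $n$ is odd. Then $\Theta$ is a fixed sign, and \eqref{e-bb} gives $b_i\psi_j-\sigma_j\Theta\psi_j\to0$ in $L^2$. Define a section of $T^*M\otimes f_j^*T^*N$ by
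$$
q_j(X,Y)=\la(c(X)\otimes\bar c(Y))\psi_j,\psi_j\ra .
$$
For $i\ne l$, the operator $c_i\otimes\bar c(\bar e_l)$ anticommutes with $b_i$. It follows that $q_j(e_i,\bar e_l)-\sigma_j\Theta\delta_{il}|\psi_j|^2\to0$ in $L^1$ for all $i,l$. Together with Step 1, this gives
\begin{equation}\label{e-q}
q_j-\sigma\Theta V^{-1}h(df_j\,\cdot,\cdot)\to0,\qquad\nabla q_j\to0\qquad\text{in }L^1 .
\end{equation}
Let $y$ be a smooth function on $N$ and consider the $1$-forms $\alpha_j=q_j(\cdot,\nabla y\circ f_j)$. They converge in $L^1$ to $\Theta V^{-1}\sigma\,d(y\circ f)$. Moreover, for unit $X,Y$,
$$
d\alpha_j(X,Y)=q_j(Y,\nabla_{df_jX}\nabla y)-q_j(X,\nabla_{df_jY}\nabla y)+O(|\nabla q_j|).
$$
This tends to zero in $L^1$ by \eqref{e-q} and the symmetry of the Hessian of $y$. Hence $\sigma\,d(y\circ f)$ is closed in the sense of distributions.

Apply this to the components of an oriented chart $\mathbf y=(y^1,\dots,y^n)$ of $N$. On a small oriented coordinate ball of $M$, we obtain a Lipschitz map $\mathbf w$ with $d\mathbf w=\sigma\,d(\mathbf y\circ f)$. The map $\mathbf u=\frac12(\mathbf y\circ f+\mathbf w)$ has differential $d(\mathbf y\circ f)$ where $\sigma=1$, and zero where $\sigma=-1$. So $|d\mathbf u|^n\le C\det d\mathbf u$ almost everywhere, that is, $\mathbf u$ is quasiregular. A quasiregular map on a domain is either constant or has positive Jacobian almost everywhere \cite[Chapter II]{Rickman}. Thus $\sigma$ is constant almost everywhere on the ball. Since $M$ is connected, the claim follows.

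\medskip
{\sl Step 3. Conclusion.}
After reversing the orientation of $M$ if necessary, $df$ is an orientation preserving isometry almost everywhere. By \cite[Section 2]{CHS}, a Lipschitz map with this property between closed connected oriented manifolds with continuous metrics is a distance isometry, provided the target is simply connected. This completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-domain}]
Glue $(\overline\Omega,g)$ to $(\Sn\setminus\Omega,h)$ using their normal collars. This gives a closed spin manifold $M$ with a continuous metric $\hat g$. The natural homeomorphism $f:M\to(\Sn,h)$ is Lipschitz and area non-increasing almost everywhere.

Since $H(g)\ge H(h)$, Miao's smoothing \cite[Section 3]{Miao} gives $C^2$ metrics which converge uniformly to $\hat g$, agree with $\hat g$ outside shrinking neighbourhoods of $\partial\Omega$, and have scalar curvature uniformly bounded below. Approximating them in $C^2$ by smooth metrics, we see that $\cR(\hat g)\ge\cR(h)\circ f$ in the sense of Definition~\ref{d-weak}. By Theorem~\ref{t-main}, $f$ is a distance isometry. Hence $g=h$ on $\Omega$.
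\end{proof}

\end{document}
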